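\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Ex}[Theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\frk}{frk}
\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\newcommand{\nvol}{\widehat{\mathrm{vol}}}
\newcommand{\QQ}{\mathbb{Q}}
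\newcommand{\ZZ}{\mathbb{Z}}

\title{A characteristic-free definition of the F-signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define a signature for normal singularities over an algebraically closed field of any characteristic, using only finite extensions and Hilbert-Samuel multiplicities, and we prove that in positive characteristic it is the F-signature. The reason is a uniqueness theorem: the Hilbert-Kunz multiplicity is the only rank function on the absolute integral closure which satisfies the classical bounds $e(I)/d!\leq\ehk(I)\leq e(I)$. In characteristic zero, the signature equals $1$ exactly at smooth points, it is positive on a $\QQ$-Gorenstein singularity exactly when this is klt, and it is multiplied by the degree under quasi-\'etale covers. For quotient singularities, toric singularities and the cone over the Fermat cubic surface it is the limit of the F-signatures of the reductions modulo $p$.
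\end{abstract}

\maketitle

\section*{Introduction}

Let $(R,\m)$ be an F-finite local domain of dimension $d$ and characteristic $p>0$, with perfect residue field. Letting $q$ run through the powers of $p$, one obtains two basic invariants,
\[
\ehk(I)=\lim_{q\to\infty}\frac{\ell(R/I^{[q]})}{q^d}
\qquad\text{and}\qquad
s(R)=\lim_{q\to\infty}\frac{\frk_R R^{1/q}}{q^d},
\]
where $I$ is an $\m$-primary ideal and $\frk$ is the largest rank of a free summand. The first is the \emph{Hilbert-Kunz multiplicity} of Kunz and Monsky \cite{Kun69,Mon83}. The second is the \emph{F-signature} of Huneke and Leuschke \cite{HL02}, whose existence is due to Tucker \cite{Tuc12}. The F-signature equals $1$ only for regular rings \cite{HL02}, it is positive exactly for strongly F-regular rings \cite{AL03}, and it is multiplied by the degree under tame covers which are \'etale in codimension one \cite{CRST18}. Neither formula has a meaning in characteristic zero.

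Brenner and Caminata \cite{BC17,BC19} set out to find a characteristic-free analogue of the F-signature, with the symmetric powers of the module of differentials in place of $R^{1/q}$. Their differential symmetric signature has the desired value $1/|G|$ on quotient singularities. However, it is $0$ on the hypersurface $xy=zw$, which has F-signature $2/3$. The differential signature of Brenner, Jeffries and N\'u\~nez-Betancourt \cite{BJNB19} is $1/4$ on this hypersurface, and by Mallory \cite{Mal21} it vanishes on the cone over a smooth complex cubic surface, a klt singularity. The perfectoid signature \cite{CLMST} does extend the F-signature, but it requires positive residue characteristic.

One can also reduce a complex singularity modulo $p$ and let $p$ grow. The resulting F-signatures are known to converge in special cases, such as diagonal hypersurfaces \cite{CSTZ}. For klt singularities they stay away from zero. This was asked in \cite{CRST18}, studied in \cite{LP26}, and recently proved by Ajit and Apsley \cite{AA26} and by Luo and Polstra \cite{LuP26}. Still, this procedure does not give a definition within characteristic zero. To our knowledge, no single definition has been available which makes sense over every field and returns the F-signature in characteristic $p$.

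In this paper we give such a definition. Let $R$ be the henselization of the local ring of a normal $d$-dimensional variety at a closed point, over an algebraically closed field, and let $R^+$ be its absolute integral closure. Dividing by degrees extends the Hilbert-Samuel multiplicity $e(I)$ to finitely generated ideals of $R^+$ containing a power of $\m$. We call \emph{normalized length} a function $\lambda$ on the finitely presented $\m$-power torsion $R^+$-modules which is additive on direct sums, is monotone and subadditive on right exact sequences, and satisfies
\[
\frac{e(I)}{d!}\leq\lambda(R^+/I)\leq e(I).
\]
The \emph{signature} of $R$ is
\[
\sigma(R)=\max_{\lambda}\ \inf_{0\neq u\in N}\ \bigl(\lambda(N\otimes_RR^+)-\lambda((N/Ru)\otimes_RR^+)\bigr),
\]
where $N$ runs through the $R$-modules of finite length.

Our first main result is Theorem \ref{thm:unique}. In positive characteristic there is exactly one normalized length, namely the Hilbert-Kunz multiplicity, and $\sigma(R)=s(R)$. Moreover, there is a Frobenius-free formula
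\begin{equation}\label{eq:formula}
\ehk(I)=\inf\ \frac{1}{[S:R]}\sum_{i=1}^n e\bigl((IS+(f_1,\dots,f_{i-1})):_Sf_i\bigr),
\end{equation}
where $S$ runs through the finite normal extensions of $R$ and $f_1,\dots,f_n$ through the sequences in $S$ ending with $1$. A formula of the same kind gives the F-signature.

The second main result is that in characteristic zero $\sigma$ behaves like the F-signature.
\begin{enumerate}
\item We have $0\leq\sigma(R)\leq1$, and $\sigma(R)=1$ if and only if $R$ is regular (Theorem \ref{thm:regular}).
\item If $R\subseteq S$ is finite and \'etale in codimension one, then $\sigma(S)=[S:R]\,\sigma(R)$ (Theorem \ref{thm:cover}). In particular, quotient singularities have signature $1/|G|$.
\item If $R$ is $\QQ$-Gorenstein, then $\sigma(R)>0$ if and only if $R$ is klt. In general, klt type implies $\sigma(R)>0$, and $\sigma(R)>0$ implies that $R$ is a rational singularity (Theorem \ref{thm:klt}).
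\item The signature is at least the upper limit of the F-signatures of the reductions of $R$ (Proposition \ref{prop:reduction}). Equality holds for quotient singularities, for toric singularities (Theorem \ref{thm:toric}) and for Fermat hypersurfaces of degree $d$ (Example \ref{ex:fermat}).
\end{enumerate}
On the two singularities mentioned above, $xy=zw$ and the Fermat cubic, we thus obtain $2/3$ and $1/8$. We do not prove that equality in (4) holds for every $R$, and we make no claim of uniqueness for normalized lengths in characteristic zero. The positivity statement in (3) relies on \cite{AA26,LuP26}.

Several ingredients come from earlier work. The first two axioms for $\lambda$ are those of a Sylvester rank function \cite{Sch85}. Normalized lengths on non-Noetherian rings go back to Faltings \cite{Fal02} and are the basis of \cite{CLMST}. The description of the F-signature as a least drop of Hilbert-Kunz multiplicities is due to Watanabe and Yoshida, Yao, and Polstra and Tucker \cite{WY04,Yao06,PT18}. The main new step is an exhaustion argument in the manner of Vitali's covering theorem: a fixed proportion of $R^+/I$ is measured exactly by $e(I)/d!$, and the rest splits into cyclic pieces to which the same remark applies.

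Section \ref{sec:prelim} contains the definitions and their formal consequences. Section \ref{sec:p} proves the uniqueness theorem. Section \ref{sec:zero} establishes the general properties of the signature, and Section \ref{sec:examples} computes it for toric rings and for some hypersurfaces.

\section{Preliminaries}\label{sec:prelim}

Let $k$ be an algebraically closed field. A \emph{germ} is the henselization of the local ring of a normal $k$-variety at a closed point. Throughout, $(R,\m)$ is a germ of dimension $d\geq2$, and $R^+$ is its integral closure in an algebraic closure of its fraction field. A \emph{cover} is a normal ring $S$ with $R\subseteq S\subseteq R^+$ which is finite over $R$. Its degree is denoted by $[S:R]$. Every cover is again a germ, and $R^+$ is the directed union of the covers. For an $R$-module $N$ we write $N^+=N\otimes_RR^+$.

An $R^+$-module is \emph{admissible} if it is finitely presented and killed by a power of $\m$. Admissible modules, and finite diagrams of them, are obtained by base change from modules of finite length over some cover. An ideal $I\subseteq R^+$ is \emph{admissible} if $R^+/I$ is. Such an ideal has the form $I_0R^+$, with $I_0$ an ideal of finite colength in a cover $S$, and we put
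\[
e(I)=e(I_0)/[S:R],\qquad e(R^+)=0.
\]
This does not depend on the choices, because multiplicities are multiplied by the degree in a finite extension. We have $e(I^n)=n^de(I)$, and $e(I)$ depends only on the integral closure of $I$. A \emph{parameter ideal} is a proper admissible ideal with $d$ generators. Every proper admissible ideal is integral over a parameter ideal contained in it. For these facts we refer to \cite{HS06}.

\begin{Def}\label{def:length}
A \emph{normalized length} for $R$ is a function $\lambda$ from the isomorphism classes of admissible modules to $\mathbb{R}_{\geq0}$ with the following properties.
\begin{enumerate}
\item[(L1)] $\lambda(M\oplus M')=\lambda(M)+\lambda(M')$.
\item[(L2)] If $M_1\to M_2\to M_3\to0$ is exact, then $\lambda(M_3)\leq\lambda(M_2)\leq\lambda(M_1)+\lambda(M_3)$.
\item[(L3)] $e(I)/d!\leq\lambda(R^+/I)\leq e(I)$ for every admissible ideal $I$.
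\end{enumerate}
We abbreviate $\lambda(R^+/I)$ to $\lambda(I)$. For a finitely generated submodule $N$ of an admissible module $M$ we put $\lambda(N\,|\,M)=\lambda(M)-\lambda(M/N)\geq0$. If $N=R^+u$, we write $\lambda(u\,|\,M)$.
\end{Def}

\begin{Def}
For a normalized length $\lambda$, let $s_\lambda(R)$ be the infimum of $\lambda(u\otimes1\,|\,N^+)$ over all $R$-modules $N$ of finite length and all $0\neq u\in N$. The \emph{signature} of $R$ is $\sigma(R)=\sup_\lambda s_\lambda(R)$.
\end{Def}

Normalized lengths exist by Theorem \ref{thm:unique} and Proposition \ref{prop:reduction}.

\begin{Rem}\label{rem:compact}
Let $\mathcal{M}$ be the set of isomorphism classes of admissible modules. Each instance of (L1)--(L3) is a closed condition on the compact space $[0,\infty]^{\mathcal{M}}$, and so is each inequality $\lambda(N^+)\geq\lambda((N/Ru)^+)+c$. A function satisfying (L1)--(L3) has finite values, since every admissible module is a quotient of some $(R^+/I)^n$. Hence the sets $\{\lambda: s_\lambda(R)\geq c\}$ are compact, and the supremum defining $\sigma(R)$ is attained.
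\end{Rem}

For the rest of this section we fix a normalized length $\lambda$.

\begin{Lemma}\label{lem:monotone}
Let $\varphi:M\to M'$ be a map of admissible modules and let $N\subseteq M$ be finitely generated. Then $\lambda(\varphi(N)\,|\,M')\leq\lambda(N\,|\,M)$. In particular, if an admissible ideal $\fa$ kills $u\in M$, then $\lambda(u\,|\,M)\leq\lambda(\fa)$.
\end{Lemma}

\begin{proof}
Apply (L1) and (L2) to the exact sequence $M\to M/N\oplus M'\to M'/\varphi(N)\to0$. For the last claim, use the map $R^+/\fa\to M$ sending $1$ to $u$.
\end{proof}

Let $I\subseteq I'$ be admissible ideals. A \emph{chain} from $I$ to $I'$ consists of elements $f_1,\dots,f_n$ with $I'=I+(f_1,\dots,f_n)$ and of admissible ideals $\fa_1,\dots,\fa_n$ with
\[
\fa_if_i\subseteq I+(f_1,\dots,f_{i-1}).
\]
We denote by $\mu(I)$ the infimum of $\sum_ie(\fa_i)$ over all chains from $I$ to $R^+$. Every chain is defined over a cover, where we may replace the $\fa_i$ by the full colon ideals. So $\mu(IR^+)$ is the right-hand side of \eqref{eq:formula} when $I\subseteq R$.

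\begin{Lemma}\label{lem:chains}
Let $I\subseteq I'$ be admissible ideals.
\begin{enumerate}
\item Every chain from $I$ to $I'$ satisfies $\lambda(I)\leq\lambda(I')+\sum_i\lambda(\fa_i)$ and $\mu(I)\leq\mu(I')+\sum_i\mu(\fa_i)$.
\item $\lambda(I)\leq\mu(I)\leq e(I)$ and $\mu(I')\leq\mu(I)$.
\item $\mu(I^n)\leq\binom{n+d-1}{d}e(I)$ for all $n\geq0$.
\item $\lambda(J)=e(J)$ for every parameter ideal $J$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The inequality for $\lambda$ in (1) follows from Lemma \ref{lem:monotone}. Multiplying the elements of a chain from $\fa_i$ to $R^+$ by $f_i$ gives a chain from $I+(f_1,\dots,f_{i-1})$ to $I+(f_1,\dots,f_i)$ with the same ideals. Concatenating such chains proves the inequality for $\mu$.

In (2), the first inequality follows from (1) and (L3), and the second from the chain $f_1=1$, $\fa_1=I$. A chain from $I$ to $R^+$ is also a chain from $I'$ to $R^+$, which gives the third.

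Let $J$ be a parameter ideal. There are $\binom{n+d-1}{d}$ monomials of degree less than $n$ in its generators. Listed by decreasing degree, they form a chain from $J^n$ to $R^+$ with all $\fa_i=J$. Taking $J\subseteq I$ with $e(J)=e(I)$ we get (3). The same chain and (L3) give $n^de(J)/d!\leq\lambda(J^n)\leq\binom{n+d-1}{d}\lambda(J)$. Letting $n\to\infty$ we get $\lambda(J)\geq e(J)$, hence (4).
\end{proof}

Let $E$ be the injective hull of $k$ over $R$ and let $\eta$ generate its socle. For a cover $S$ we have the natural isomorphism
\begin{equation}\label{eq:dual}
E\otimes_RS\cong\Hom_R(\Hom_R(S,R),E).
\end{equation}
It shows that the annihilator of $\eta\otimes1$ in $S$ is the \emph{non-splitting ideal}
\[
I(S)=\{c\in S:\ \varphi(c)\in\m\text{ for all }\varphi\in\Hom_R(S,R)\}.
\]

\begin{Lemma}\label{lem:hull}
The number $s_\lambda(R)$ is the infimum of $\lambda(u\,|\,M)$ over all admissible modules $M$ and all $u\in M$ for which some map $M\to E^+$ sends $u$ to $\eta\otimes1$. In particular, $s_\lambda(R)\leq\mu(I(S)R^+)$ for every cover $S$.
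\end{Lemma}

\begin{proof}
If $N$ has finite length and $0\neq u\in N$, then the map $Ru\to E$ with $u\mapsto\eta$ extends to $N$. So $(N^+,u\otimes1)$ is one of the pairs in the statement. Conversely, $E^+$ is the direct limit of the modules $N^+$ with $N\subseteq E$ of finite length. Since $M$ is finitely presented, a map as in the statement lifts to a map $M\to N^+$ with $u\mapsto\eta\otimes1$, and Lemma \ref{lem:monotone} applies. For the last claim take $M=R^+/I(S)R^+$ and $u=1$.
\end{proof}

For a rational number $t=a/b\geq0$ we write $f\in\overline{J^t}$ if $f^b$ is integral over $J^a$. The next lemma is a quantitative Brian\c{c}on-Skoda theorem. In positive characteristic, bounds of this shape for the F-signature of graded Gorenstein rings appear in \cite{WY04,Pan23}.

\begin{Lemma}\label{lem:BS}
Let $J$ be a parameter ideal and let $f\in\overline{J^t}$ with $0\leq t\leq d$. Then
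\[
\lambda(f\,|\,R^+/J)\leq\frac{2e(J)}{d!}\Bigl(\frac{d-t}{2}\Bigr)^d.
\]
\end{Lemma}

\begin{proof}
Put $r=(d-t)/2$. Let $n$ tend to infinity through integers for which $nr$ and $nt$ are integers, and put $m=n(t+r)=n(d-r)$. Let $J_n=(y_1,\dots,y_d)$ be generated by $n$-th roots of the generators of $J$, so that $e(J_n)=e(J)/n^d$. Put $\fb=J_n^m+fJ_n^{nr}$. We estimate the three steps
\[
J\subseteq J+J_n^m\subseteq J+\fb\subseteq J+\fb+(f).
\]

The monomials $y^\alpha$ with all $\alpha_i<n$ and $|\alpha|\geq m$, listed by decreasing degree, form a chain from $J$ to $J+J_n^m$ with all $\fa_i=J_n$. The substitution $\alpha_i\mapsto n-1-\alpha_i$ shows that there are at most $\binom{nr}{d}$ of them. Thus $\lambda$ drops by at most $e(J)r^d/d!$ in the first step.

The ideal $\fb$ is integral over $J_n^m$. By Lemma \ref{lem:monotone}, Lemma \ref{lem:chains} and (L3), the drop in the second step is at most
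\[
\lambda(J_n^m)-\lambda(\fb)\leq\Bigl(\binom{m+d-1}{d}-\frac{m^d}{d!}\Bigr)\frac{e(J)}{n^d}=o(1).
\]
The drop in the third step is at most $\lambda(J_n^{nr})\leq e(J)r^d/d!+o(1)$. Since $\lambda(J+(f))\geq\lambda(J+\fb+(f))$, the sum of the three drops bounds $\lambda(f\,|\,R^+/J)$.
\end{proof}

\section{Signature in positive characteristic}\label{sec:p}

\subsection{A covering lemma}
The following lemma holds in every characteristic, and we will use it again for toric rings. It turns a comparison up to a constant factor into an exact inequality.

\begin{Lemma}\label{lem:cover}
Let $\mathcal{C}$ be a family of admissible ideals $I$, each with a weight $w(I)\geq0$, and let $0<c\leq1$. Assume that every member $I$ of $\mathcal{C}$ has the following properties.
\begin{enumerate}
\item $c\,w(I)\leq e(I)/d!\leq w(I)$.
\item For arbitrarily large $n$ there is an admissible ideal $I_n$ such that $I_n^n$ contains $I$ and is integral over it, and such that for every $\varepsilon>0$ there is a chain from $I$ to $I_n^n$ with all $\fa_i$ in $\mathcal{C}$ and
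\[
\sum_iw(\fa_i)\leq w(I)-\frac{e(I)}{d!}+\varepsilon.
\]
\end{enumerate}
Then $\mu(I)\leq w(I)$ for every $I$ in $\mathcal{C}$.
\end{Lemma}

\begin{proof}
We have $\mu\leq e\leq d!\,w$ on $\mathcal{C}$. So there is a smallest real number $K\geq1$ such that $\mu\leq Kw$ on $\mathcal{C}$. Fix $I$ in $\mathcal{C}$. Since $e(I_n)=e(I)/n^d$, Lemma \ref{lem:chains} gives
\[
\mu(I)\leq\mu(I_n^n)+\sum_i\mu(\fa_i)\leq\binom{n+d-1}{d}\frac{e(I)}{n^d}+K\Bigl(w(I)-\frac{e(I)}{d!}+\varepsilon\Bigr).
\]
Letting $\varepsilon\to0$ and $n\to\infty$, we obtain
\[
\mu(I)\leq Kw(I)-(K-1)\frac{e(I)}{d!}\leq\bigl(K-c(K-1)\bigr)w(I).
\]
The constant $K-c(K-1)$ is at least $1$ and does not depend on $I$. By minimality of $K$, we get $K=1$.
\end{proof}

\subsection{The Hilbert-Kunz length}
For the rest of this section assume $\chara k=p>0$. If $N$ is a module of finite length over a cover $S$, the limit
\[
\ehk(N)=\lim_{q\to\infty}\ell(N\otimes_SS^{1/q})/q^d
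\]
exists \cite{Mon83,Sei89}, and $\ehk(S/I)$ is the usual $\ehk(I)$. A larger cover $S'$ is a free $S$-module of rank $[S':S]$ up to modules of dimension less than $d$, so $\ehk(N\otimes_SS')=[S':S]\,\ehk(N)$. Therefore
\[
h(N\otimes_SR^+)=\ehk(N)/[S:R]
\]
is a well-defined function on admissible modules. It satisfies (L1) and (L2) because tensor products are right exact, and (L3) is the classical comparison with the Hilbert-Samuel multiplicity (see \cite{Hun13}). So $h$ is a normalized length.

What is special about $h$ is that the last inequality of Lemma \ref{lem:monotone} is asymptotically sharp. The proof uses Tucker's uniform estimate \cite{Tuc12}, whose short derivation we include.

\begin{Lemma}\label{lem:colon}
Let $M$ be admissible, $u\in M$ and $\varepsilon>0$. There is an admissible ideal $\fa$ with $\fa u=0$ and $h(\fa)\leq h(u\,|\,M)+\varepsilon$.
\end{Lemma}

\begin{proof}
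Write $M=N\otimes_SR^+$ with $u\in N$, and let $\fb\subseteq S$ be the annihilator of $N$. Define $\fa_q\subseteq S$ by requiring that $\fa_q^{1/q}\subseteq S^{1/q}$ be the annihilator of $u\otimes1\in N\otimes_SS^{1/q}$. Then $\fa_q\supseteq\fb^{[q]}$, and
\[
\ell(S/\fa_q)=\ell(N\otimes_SS^{1/q})-\ell((N/Su)\otimes_SS^{1/q})=q^d[S:R]\,h(u\,|\,M)+o(q^d).
\]

Choose an exact sequence $S^{\oplus p^d}\to S^{1/p}\to T\to0$ with $\dim T<d$, and a constant $C$ such that $\ell(T/\fb^{[q]}T)\leq Cq^{d-1}$ for all $q$. For a power $Q$ of $p$, tensoring the sequence with $S/\fa_q^{[Q]}$ gives
\[
\ell(S/\fa_q^{[pQ]})\leq p^d\,\ell(S/\fa_q^{[Q]})+C(qQ)^{d-1}.
\]
We divide by $(pQ)^d$ and sum over $Q=1,p,p^2,\dots$, and find $\ehk(\fa_q)\leq\ell(S/\fa_q)+Cq^{d-1}$. The ideal $\fa=\fa_q^{1/q}R^+$ kills $u$, and $h(\fa)=\ehk(\fa_q)/(q^d[S:R])$. So it has the required property for large $q$.
\end{proof}

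\subsection{Uniqueness}
We recall the theorem of Polstra and Tucker \cite{PT18}: the F-signature of an F-finite local domain is the infimum of $\ehk(I)-\ehk(I+(f))$ over all $\m$-primary ideals $I$ and all $f\notin I$.

\begin{Theorem}\label{thm:unique}
Let $R$ be a germ of positive characteristic.
\begin{enumerate}
\item $h(I)=\mu(I)$ for every admissible ideal $I$. In particular, formula \eqref{eq:formula} holds.
\item The function $h$ is the only normalized length for $R$.
\item $\sigma(R)=s(R)=\inf_S\mu(I(S)R^+)$, where $S$ runs through the covers of $R$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(1) We have $h\leq\mu$ by Lemma \ref{lem:chains}. For the converse we apply Lemma \ref{lem:cover} to the family of all admissible ideals, with $w=h$ and $c=1/d!$. Its first hypothesis is (L3). Given $I$ and a power $q$ of $p$, let $I_q$ be generated by the $q$-th roots of the generators of $I$. Then $I=I_q^{[q]}\subseteq I_q^q$, and $I_q^q$ is integral over $I$. Let $f_1,\dots,f_n$ generate $I_q^q$. By Lemma \ref{lem:colon} we can complete them to a chain from $I$ to $I_q^q$ with
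\[
h(\fa_i)\leq h\bigl(I+(f_1,\dots,f_{i-1})\bigr)-h\bigl(I+(f_1,\dots,f_i)\bigr)+\varepsilon/n.
\]
The sum of the right-hand sides is $h(I)-h(I_q^q)+\varepsilon$, and $h(I_q^q)\geq e(I_q^q)/d!=e(I)/d!$. So the second hypothesis holds too, and $\mu\leq h$.

(2) Let $\lambda$ be a normalized length. For $M$, $u$ and $\fa$ as in Lemma \ref{lem:colon}, part (1) gives
\[
\lambda(u\,|\,M)\leq\lambda(\fa)\leq\mu(\fa)=h(\fa)\leq h(u\,|\,M)+\varepsilon.
\]
Thus $\lambda(u\,|\,M)\leq h(u\,|\,M)$ for all $M$ and $u$. An admissible module $M$ is a quotient of $F=(R^+/J)^n$, for some parameter ideal $J$, by a finitely generated submodule. So we can pass from $F$ to $M$, and then from $M$ to $0$, by killing one element at a time. At each step $\lambda$ drops by no more than $h$ does. The total drops agree, since $\lambda(F)=n\,e(J)=h(F)$ by Lemma \ref{lem:chains}. Hence the drops agree at every step, and $\lambda(M)=h(M)$.

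(3) By (2) we have $\sigma(R)=s_h(R)$, and $s_h(R)\leq s(R)$ by the theorem of Polstra and Tucker. Let $N$ have finite length and let $0\neq u\in N$. If $R^{1/q}$ has a free summand of rank $a$, then the image of $Ru\otimes_RR^{1/q}$ in $N\otimes_RR^{1/q}$ contains $(Ru)^{\oplus a}$. This shows $h(u\otimes1\,|\,N^+)\geq s(R)$, so $s_h(R)=s(R)$.

By Lemma \ref{lem:hull}, $s(R)\leq\mu(I(S)R^+)$ for all $S$. By Lemmas \ref{lem:hull} and \ref{lem:colon}, for every $\varepsilon>0$ there is an admissible ideal $\fa$ which kills $\eta\otimes1\in E^+$ and has $h(\fa)\leq s(R)+\varepsilon$. Its generators lie in $I(S)$ for a large cover $S$. Then $\mu(I(S)R^+)\leq\mu(\fa)=h(\fa)\leq s(R)+\varepsilon$.
\end{proof}

\begin{Rem}
The theorem holds with the same proof for every complete normal local domain of characteristic $p$ with algebraically closed residue field.
\end{Rem}

\section{Signature in characteristic zero}\label{sec:zero}

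\subsection{Reduction modulo $p$}
Assume $\chara k=0$ and let $R$ be the germ of $(X,x)$. Choose a model of $(X,x)$ over a finitely generated subring $A\subseteq k$. For the closed points $\fp$ of a dense open subset of $\Spec A$, the geometric fibre defines a germ $R_\fp$ of dimension $d$ and positive characteristic. We put
\[
\bar s(R)=\sup\{c\geq0:\ \text{the points $\fp$ with $s(R_\fp)\geq c$ are dense in $\Spec A$}\}.
\]
If the model is defined over $\ZZ$, this is $\limsup_{p\to\infty}s(R_p)$.

\begin{Prop}\label{prop:reduction}
In characteristic zero, normalized lengths exist and $\sigma(R)\geq\bar s(R)$.
\end{Prop}

\begin{proof}
Let $c\geq0$ be such that the points with $s(R_\fp)\geq c$ are dense. We look for a function satisfying (L1)--(L3) and the inequalities $\lambda(N^+)\geq\lambda((N/Ru)^+)+c$ for all $0\neq u\in N$. By the compactness noted in Remark \ref{rem:compact}, it suffices to satisfy finitely many of these conditions at a time.

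The finitely many modules, isomorphisms, right exact sequences and ideals involved are defined over one cover $S$. The inclusion $R\subseteq S$ is induced by a morphism of pointed normal varieties $(Y,y)\to(X,x)$. Since our modules have finite length and our ideals have finite colength, they come from $\cO_{Y,y}$. We spread all these data out over a finitely generated subring $A'\subseteq k$ containing $A$. By generic freeness, applied also to the associated graded rings of the ideals, we may localize $A'$ so that the following holds on every geometric fibre. The germs are normal of dimension $d$, the sequences remain exact, the elements $u$ remain non-zero, and the given ideals, together with $\m\subseteq R$ and $\m S\subseteq S$, keep their Hilbert-Samuel functions. In particular $R_\fp\subseteq S_\fp$ is a finite extension of degree $[S:R]$, as this degree is the ratio of the multiplicities of $\m S$ and $\m$.

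By Chevalley's theorem there is a closed point $\fp$ of $\Spec A'$ with $s(R_\fp)\geq c$. For the finitely many $S$-modules $M$ under consideration, put $\lambda(M\otimes_SR^+)=\ehk(M_\fp)/[S:R]$. These are values of the normalized length $h$ of $R_\fp$, and $s_h(R_\fp)=s(R_\fp)\geq c$. So the chosen conditions are satisfied.
\end{proof}

\subsection{Regular rings and quasi-\'etale covers}
The results of this subsection hold in every characteristic.

\begin{Lemma}\label{lem:exact}
Let $R$ be Cohen-Macaulay and let $\lambda$ be a normalized length. Let $R'$ be a local $R$-algebra, free of finite rank $r$, with an $R$-algebra map $R'\to R^+$. If $\lambda(k\otimes_{R'}R^+)=1/r$, then $\lambda(N\otimes_{R'}R^+)=\ell(N)/r$ for every $R'$-module $N$ of finite length.
\end{Lemma}

\begin{proof}
Write $N$ as a quotient of $F=(R'/JR')^n$, where $J$ is generated by a system of parameters of $R$. Then $\lambda(F\otimes_{R'}R^+)=n\,e(J)=\ell(F)/r$. Pass from $F$ to $N$ and then to $0$ by killing one simple submodule at a time. There are $\ell(F)$ steps, and by (L2) each lowers $\lambda$ by at most $1/r$. So each lowers it by exactly $1/r$.
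\end{proof}

In the next proof we borrow from Aberbach and Enescu \cite{AE08} the idea of adjoining roots of a minimal reduction one at a time.

\begin{Theorem}\label{thm:regular}
We have $0\leq\sigma(R)\leq1$, and $\sigma(R)=1$ if and only if $R$ is regular.
\end{Theorem}

\begin{proof}
Choose $\lambda$ with $s_\lambda(R)=\sigma(R)$, and let $J=(x_1,\dots,x_d)$ be a minimal reduction of $\m$. A composition series of $R/J$ gives
\begin{equation}\label{eq:one}
e(J)=\lambda((R/J)^+)\geq\sigma(R)\,\ell(R/J)\geq\sigma(R)\,e(J),
\end{equation}
so $\sigma(R)\leq1$. If $R$ is regular, then $\lambda(k^+)=e(\m)=1$, and Lemma \ref{lem:exact} with $R'=R$ shows that $\sigma(R)=1$.

Assume now that $\sigma(R)=1$. Then equality holds in \eqref{eq:one}, so $R$ is Cohen-Macaulay and every step of the composition series lowers $\lambda$ by exactly $1$. The last step gives $\lambda(k^+)=1$. Extend the $x_i$ to a minimal system of generators $x_1,\dots,x_d,z_1,\dots,z_m$ of $\m$. For $0\leq i\leq d$ consider the local ring
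\[
R_i=R[T_1,\dots,T_i]/(T_1^d-x_1,\dots,T_i^d-x_i),
\]
which is free of rank $d^i$ over $R$. We map these rings to $R^+$ by choosing roots of the $x_j$. We claim that $\lambda(N\otimes_{R_i}R^+)=\ell(N)/d^i$ for every $R_i$-module $N$ of finite length.

For $i=0$ this is Lemma \ref{lem:exact}. Assume it for some $i<d$, and put $T=T_{i+1}$ and
\[
\fb=(T_1,\dots,T_i,x_{i+2},\dots,x_d,z_1,\dots,z_m).
\]
In $R_i$, the ideals $\fb+(x_{i+1})$ and $\fb+(x_{i+1}^2)$ have colengths $1$ and $2$. So the numbers $\delta_j=\lambda\bigl(T^j\,|\,R^+/(\fb,T^{j+1})\bigr)$ satisfy
\[
\delta_0+\dots+\delta_{d-1}=d^{-i}=\delta_d+\dots+\delta_{2d-1}.
\]
Lemma \ref{lem:monotone}, applied to multiplication by $T$, gives $\delta_0\geq\delta_1\geq\dots\geq\delta_{2d-1}$. Hence all these numbers are equal, and $\lambda(k\otimes_{R_{i+1}}R^+)=\delta_0=d^{-i-1}$. The claim for $i+1$ now follows from Lemma \ref{lem:exact}.

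Suppose that $m\geq1$, and let $J'=(T_1,\dots,T_d)R^+$. The element $z_1$ is non-zero in $R_d/(T_1,\dots,T_d)=R/J$, so $\lambda(z_1\,|\,R^+/J')>0$ by the claim. On the other hand $z_1$ is integral over $J\subseteq(J')^d$, so $\lambda(z_1\,|\,R^+/J')=0$ by Lemma \ref{lem:BS}. Therefore $m=0$, and $R$ is regular.
\end{proof}

A cover is \emph{quasi-\'etale} if it is \'etale in codimension one. For the F-signature, the following rule is due to Carvajal-Rojas, Schwede and Tucker \cite{CRST18}, and we use the trace as they do.

\begin{Theorem}\label{thm:cover}
Let $S$ be a quasi-\'etale cover of $R$ whose degree $r$ is invertible in $k$. Then $\sigma(S)=r\,\sigma(R)$.
\end{Theorem}

\begin{proof}
We have $S^+=R^+$, and the normalized lengths for $S$ are exactly the functions $r\lambda$ with $\lambda$ a normalized length for $R$. The map $S\to\Hom_R(S,R)$ sending $1$ to the trace is an isomorphism in codimension one between reflexive modules, hence an isomorphism. By \eqref{eq:dual}, $E\otimes_RS$ is isomorphic to $\Hom_R(S,E)$, which is the injective hull of $k$ over $S$. The element $\eta\otimes1$ corresponds to the map $c\mapsto\Tr(c)\eta$. This map generates the socle, because $\Tr(1)=r$ is a unit and the trace sends the maximal ideal of $S$ into $\m$. So the pair $(E^+,\eta\otimes1)$ is the same for $R$ and for $S$, and Lemma \ref{lem:hull} gives $s_{r\lambda}(S)=r\,s_\lambda(R)$.
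\end{proof}

In particular we obtain the value found in \cite{WY04} for the F-signature and in \cite{BC19} for the differential symmetric signature.

\begin{Cor}\label{cor:quotient}
Let $G\subseteq\mathrm{GL}(d,k)$ be a finite group without pseudo-reflections whose order is invertible in $k$. The germ of $\mathbb{A}^d_k/G$ at the origin has signature $1/|G|$.
\end{Cor}

\subsection{Positivity}
We return to $\chara k=0$, and refer to \cite{KM98} for rational, canonical and klt singularities. A germ is of \emph{klt type} if it becomes a klt pair with some effective boundary. The next lemma turns poles of canonical forms into elements to which Lemma \ref{lem:BS} applies. The duality argument is the one of Lipman and Teissier \cite{LT81}.

\begin{Lemma}\label{lem:cech}
Let $(D,\mathfrak{n})$ be a normal local domain of dimension $n\geq2$, essentially of finite type over $k$. Let $J=(x_1,\dots,x_n)$ be $\mathfrak{n}$-primary, let $W$ be its normalized blow-up, with exceptional prime divisors $F_j$, and let $G=\sum_jg_jF_j$ with integers $g_j\geq0$. If $\Gamma(W,\omega_W(-G))\neq\omega_D$, then for all large $N$ there is $u\in D\setminus(x_1^N,\dots,x_n^N)$ with
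\[
\ord_{F_j}(u)\geq Nn\ord_{F_j}(J)-g_j\quad\text{for all }j.
\]
\end{Lemma}

\begin{proof}
Let $Z$ be the closed fibre of $W$. Since $W\setminus Z$ is the punctured spectrum of $D$, there is an exact sequence
\[
H^{n-1}(W,\cO_W(G))\to H^n_{\mathfrak{n}}(D)\to H^n_Z(W,\cO_W(G)).
\]
By Grothendieck duality and local duality, the second map is Matlis dual to the inclusion $\Gamma(W,\omega_W(-G))\subseteq\omega_D$. So it is not injective, and some class in $H^{n-1}(W,\cO_W(G))$ has non-zero image in $H^n_{\mathfrak{n}}(D)$. The scheme $W$ is covered by the $n$ affine charts on which $x_i$ generates $J\cO_W$, and the class is represented by a section of $\cO_W(G)$ on their intersection. For large $N$ this section has the form $u/(x_1\cdots x_n)^N$ with $u\in\Gamma(W,J^{Nn}\cO_W(G))\subseteq D$. Its \v{C}ech class in $H^n_{\mathfrak{n}}(D)$ is non-zero, so $u\notin(x_1^N,\dots,x_n^N)$.
\end{proof}

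\begin{Prop}\label{prop:rational}
If $\sigma(R)>0$, then $R$ is a rational singularity.
\end{Prop}

\begin{proof}
Choose $\lambda$ with $s_\lambda(R)>0$. Suppose first that $R$ is not Cohen-Macaulay. Then there are a system of parameters $x_1,\dots,x_d$, an index $i<d$ and an element $u\notin(x_1,\dots,x_i)$ with $x_{i+1}u\in(x_1,\dots,x_i)$. Replacing $x_{i+1},\dots,x_d$ by powers, we may assume $u\notin J=(x_1,\dots,x_d)$. Let $J'$ be obtained from $J$ by squaring $x_{i+1}$. Then $(J,u)\,x_{i+1}\subseteq J'$, and so
\[
e(J)=e(J')-e(J)=\lambda(x_{i+1}\,|\,R^+/J'R^+)\leq\lambda\bigl((J,u)R^+\bigr)\leq e(J)-s_\lambda(R).
\]
This is absurd, so $R$ is Cohen-Macaulay.

Let $R$ be the henselization of $O=\cO_{X,x}$, and suppose that $O$ is not a rational singularity. By Kempf's criterion \cite[Theorem 5.10]{KM98}, we have $\pi_*\omega_Y\neq\omega_O$ for a resolution $\pi:Y\to\Spec O$. Let $P$ be a minimal prime of $\omega_O/\pi_*\omega_Y$, of height $n\geq2$, and put $D=O_P$. Some element of $\omega_D$ has a pole along a prime divisor $F$ with centre $P$. Choose $a_0,\dots,a_{n-1}\in PD$, all of the same order $b$ along $F$, such that the residues of the $a_i/a_0$ on $F$ are algebraically independent over the residue field of $D$. Then $F$ appears as a divisor on the normalized blow-up $W$ of $\mathfrak{q}D$, where $\mathfrak{q}=\{a\in O:\ord_F(a)\geq b\}$. In particular $\Gamma(W,\omega_W)\neq\omega_D$.

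General $k$-linear combinations $x_1,\dots,x_n$ of generators of the $P$-primary ideal $\mathfrak{q}$ generate a reduction of $\mathfrak{q}D$ and form part of a system of parameters of $O$. We apply Lemma \ref{lem:cech} with $G=0$, replace the $x_i$ by powers, and clear denominators outside $P$. This gives $u\in O\setminus(x_1,\dots,x_n)$ which is integral over $(x_1,\dots,x_n)^n$. Complete the $x_i$ to a system of parameters by elements $y_1,\dots,y_{d-n}$, chosen so that $u$ does not belong to the ideal it generates. For $N\geq1$ put
\[
J_N=(x_1,\dots,x_n,y_1^N,\dots,y_{d-n}^N),\qquad u_N=u\,(y_1\cdots y_{d-n})^{N-1}.
\]
Since $R$ is Cohen-Macaulay, $u_N\notin J_NR$. Moreover $u_N\in\overline{J_N^t}$ for $t=d-(d-n)/N$, and $e(J_N)=N^{d-n}e(J_1)$. Lemma \ref{lem:BS} now bounds $s_\lambda(R)$ by a constant times $N^{-n}$, a contradiction for large $N$.
\end{proof}

We use the following theorem of Ajit and Apsley \cite{AA26} and of Luo and Polstra \cite{LuP26}. If $R$ is of klt type, then there is $c>0$ such that $s(R_\fp)\geq c$ for all closed points $\fp$ of a dense open subset of $\Spec A$.

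\begin{Theorem}\label{thm:klt}
Let $R$ be a germ of characteristic zero. Then
\[
R\text{ is of klt type}\ \Longrightarrow\ \sigma(R)>0\ \Longrightarrow\ R\text{ is a rational singularity}.
\]
If $R$ is $\QQ$-Gorenstein, then $\sigma(R)>0$ if and only if $R$ is klt.
\end{Theorem}

\begin{proof}
The first implication follows from the theorem just quoted and Proposition \ref{prop:reduction}. The second is Proposition \ref{prop:rational}. Let $R$ be $\QQ$-Gorenstein with $\sigma(R)>0$, and let $S$ be its index one cover. This cover is quasi-\'etale, so $\sigma(S)>0$ by Theorem \ref{thm:cover}. Thus $S$ is a rational singularity with $\omega_S\cong S$. It follows that $S$ is canonical and that $R$ is klt \cite[Corollaries 5.24 and 5.21]{KM98}.
\end{proof}

The same lemmas compare the signature with the normalized volume. By \cite{LX20}, the normalized volume $\nvol(R)$ of a klt germ is the infimum of $A(F)^d\vol(\ord_F)$ over its Koll\'ar components $F$, where $A(F)$ is the log discrepancy. By \cite{XZ21}, it is multiplied by the degree under quasi-\'etale covers.

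\begin{Cor}
If $R$ is klt, then $\sigma(R)\leq\nvol(R)/(2^{d-1}d!)$.
\end{Cor}

\begin{proof}
Passing to the index one cover, we may assume $\omega_R\cong R$. A Koll\'ar component $F$ is the only exceptional divisor of the normalized blow-up $W$ of some $\m$-primary ideal $J=(x_1,\dots,x_d)$. If $b=\ord_F(J)$, then $e(J)=b^d\vol(\ord_F)$. A generator of $\omega_R$ vanishes to order $A(F)-1$ along $F$, so Lemma \ref{lem:cech} applies with $G=A(F)F$. For large $N$ it gives an element of $\overline{(x_1^N,\dots,x_d^N)^t}$ outside $(x_1^N,\dots,x_d^N)$, where $t=d-A(F)/(Nb)$. By Lemma \ref{lem:BS}, $\sigma(R)\leq A(F)^d\vol(\ord_F)/(2^{d-1}d!)$.
\end{proof}

\section{Signature of toric rings and of hypersurfaces}\label{sec:examples}

Let $C\subseteq\mathbb{R}^d$ be a pointed rational polyhedral cone of dimension $d$, and let $v_1,\dots,v_r$ be the primitive integral linear forms, non-negative on $C$, which define its facets. Let $R$ be the germ of $\Spec k[C\cap\ZZ^d]$ at the torus-fixed point. The lattices $\frac1n\ZZ^d$ define covers $R_n$ of degree $n^d$, which we embed compatibly in $R^+$. So there is a monomial $\chi^u\in R^+$ for every $u\in C\cap\QQ^d$. We put
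\[
P=\{z\in\mathbb{R}^d:\ 0\leq v_j(z)<1\text{ for all }j\}.
\]
In positive characteristic, $s(R)=\vol(P)$ \cite{WY04,Sin05,VK11}.

For a finite set $U\subseteq C\cap\QQ^d$ such that $\Omega(U)=C\setminus(U+C)$ is bounded, let $I_U$ be the admissible ideal generated by the $\chi^u$ with $u\in U$, and let $w(U)=\vol\Omega(U)$. We will use the following observation twice.

\begin{Rem}\label{rem:approx}
Let $B\subseteq C$ be a finite union of polyhedra such that $B+C\subseteq B$ and $C\setminus B$ is bounded. Then $\vol(C\setminus B)$ is the infimum of $w(U)$ over the sets $U\subseteq B$ as above. Indeed, $\Omega(U)$ is bounded as soon as $U$ meets every extremal ray of $C$, and every interior point of $B$ lies in $u+C$ for some rational $u\in B$.
\end{Rem}

\begin{Lemma}\label{lem:toric}
For every $U$ as above, $\mu(I_U)\leq w(U)$.
\end{Lemma}

\begin{proof}
We check the hypotheses of Lemma \ref{lem:cover} for the ideals $I_U$ with the weights $w(U)$. Let $\Delta=C\setminus\conv(U+C)$. The formula for the multiplicity of a monomial ideal reads $e(I_U)/d!=\vol(\Delta)$. Clearly $\Delta\subseteq\Omega(U)$. By Carath\'eodory's theorem, a point of $(d+1)\conv(U)$ is a non-negative combination of $d+1$ points of $U$ with coefficients adding up to $d+1$, so it lies in $U+C$. Hence $\Omega(U)\subseteq(d+1)\Delta$, and the first hypothesis holds with $c=(d+1)^{-d}$.

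For the second, take $I_n=I_{U/n}$. Then $I_n^n=I_{U'}$, where $U'$ is the set of averages of $n$ elements of $U$. So $I_n^n$ contains $I_U$ and is integral over it, and $w(U')\geq\vol(\Delta)$. We pass from $U$ to $U'$ by adding one point at a time. Adding a point $u$ to a set $V$ removes from $\Omega(V)$ the region $u+(C\setminus B)$, where $B=\{z\in C:u+z\in V+C\}$. The monomials with exponents in $B$ multiply $\chi^u$ into $I_V$. By Remark \ref{rem:approx}, we obtain a chain from $I_U$ to $I_{U'}$, made of ideals of our family, whose weights add up to at most $w(U)-w(U')+\varepsilon\leq w(U)-e(I_U)/d!+\varepsilon$.
\end{proof}

\begin{Theorem}\label{thm:toric}
In every characteristic, the toric germ $R$ has signature $\sigma(R)=\vol(P)$.
\end{Theorem}

\begin{proof}
The inequality $\sigma(R)\geq\vol(P)$ follows from Theorem \ref{thm:unique} and Proposition \ref{prop:reduction}. For the converse, let $u\in\frac1n\ZZ^d$ be a point of $C\setminus P$. The monomials with exponents in $u+\ZZ^d$ generate a direct summand of the $R$-module $R_n$, equal to $\chi^uR(D)$. Here $D=\sum_j\lfloor v_j(u)\rfloor D_j$, and the $D_j$ are the invariant prime divisors. As $D$ is effective and non-zero, $\Hom_R(R(D),R)=R(-D)\subseteq\m$. Hence $\chi^u\in I(R_n)$.

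It follows that for $U\subseteq C\setminus P$ we have $I_U\subseteq I(R_n)R^+$ for a suitable $n$. By Lemmas \ref{lem:hull} and \ref{lem:toric}, $\sigma(R)\leq\mu(I_U)\leq w(U)$. Remark \ref{rem:approx} with $B=C\setminus P$ concludes the proof.
\end{proof}

\begin{Ex}
The hypersurface $xy=zw$ is toric with $\vol(P)=2/3$ \cite{Sin05}. So its signature is $2/3$ over every algebraically closed field. This is the ring with which \cite{BC19} separated the differential symmetric signature from the F-signature.
\end{Ex}

\begin{Ex}\label{ex:fermat}
Let $\chara k=0$ and let $R$ be the germ at the origin of the hypersurface $x_0^d+\dots+x_d^d=0$. The ideal $J=(x_1,\dots,x_d)$ has multiplicity $d$, and $x_0^{d-1}\in\overline{J^{d-1}}\setminus J$. So Lemma \ref{lem:BS} gives $\sigma(R)\leq1/(2^{d-1}(d-1)!)$. Caminata, Shideler, Tucker and Zerman \cite{CSTZ} proved that $s(R_p)$ converges to this number. By Proposition \ref{prop:reduction},
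\[
\sigma(R)=\lim_{p\to\infty}s(R_p)=\frac{1}{2^{d-1}(d-1)!}.
\]
For $d=3$ the signature is $1/8$. Here the numbers $s(R_p)$ vary with $p$ \cite{CSTZ}, and both the differential symmetric signature and the differential signature are $0$ \cite{BC19,Mal21}.
\end{Ex}

\end{document}
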